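\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Renewal in the Fr\"ohlich polaron and the end point of its energy band}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the lowest energy $E(P)$ of the three-dimensional Fr\"ohlich polaron at total momentum $P$, without ultraviolet cutoff. It has long been expected that $E(P)$ reaches the essential spectrum at a finite momentum, beyond which there is no ground state. To our knowledge this was known only at weak coupling. We prove it for every coupling constant, with a polynomial bound on the critical momentum. We also show that the band meets the continuum quadratically and that the quasi-particle weight vanishes linearly there. The phonons are viewed as the customers of an infinite-server queue, which regenerates when it empties. The main step is to dominate the busy periods of the phonons of large momentum by a subcritical chain, which yields an exponential moment at the critical exponent.
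\end{abstract}

\section{Introduction and main results}\label{sec:intro}

The polaron was introduced by Fr\"ohlich \cite{Fr} as a model of an electron which moves through an ionic crystal and drags a cloud of phonons with it. It has since served as a test case in solid state physics, spectral theory and probability, see \cite{Mo06,Se} for surveys. The total momentum $P$ is conserved, and the lowest energy $E(P)$ at given $P$ is called the energy-momentum relation. For every $P$ the continuum starts at $E(0)+1$, the energy of a polaron at rest together with a free phonon carrying all the momentum.

For small $P$, the energy $E(P)$ is an eigenvalue below this threshold. Spohn \cite{Sp} showed for models of this type that it remains so for all $P$ in dimensions one and two. In dimension three the band is expected instead to end at a finite momentum, above which the polaron sheds a phonon and has no ground state. The theory of Pitaevskii \cite{Pi} predicts a quadratic contact with the continuum; see also \cite{WP} and the simulations in \cite{PS}. As far as we know, the existence of the end point has been proved only at weak coupling \cite{AMZ,Da}, and the general case is left open in \cite{Sp,Mo06,Po}. Here we prove it for all coupling constants and obtain the predicted exponents.

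The difficulty is that one must decide whether a threshold with no explicit expression is attained exactly. Estimates of $E(P)$ with an error term cannot do this, however small the error.

We follow a scheme used by Costa, Graham, Marsalle and Tran \cite{CGMT} for Hawkes processes with inhibition. Such a process regenerates whenever its memory window is empty. To control the regeneration times, these authors discard the inhibition. This produces a dominating process made of subcritical clusters, whose excursions are the busy periods of an $M/G/\infty$ queue. We borrow this scheme, and none of their estimates.

In our setting the phonons form an infinite-server queue, and the kinetic energy of the electron plays the part of the inhibition. The existence of the end point amounts to an exponential moment of the cycles, at exactly the exponent $E(0)+1$. Discarding the inhibition altogether would lose this exponent. We therefore apply the domination only to an auxiliary queue, made of the phonons of large momentum. Its busy periods are covered by chains of customers. Once such a chain is fixed, we drop the constraints that its choice imposes on the other customers. These then form a complete polaron again, so that the exact threshold is preserved, and the sum over chains turns out to be subcritical.

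To describe the end point, we cut the paths at the arrival of a single customer. This gives a Harnack inequality which compares all relevant quantities with the weight of the empty state, and from it two differential inequalities for the Green function.

\subsection{Definitions and notations}

\subsubsection*{Configuration space}

Fix a coupling constant $\alpha>0$ and set
\[
\nu(dk)=\frac{\alpha}{2\pi^2|k|^2}\,dk\,,\qquad k\in\R^3 .
\]
Let $\X$ be the set of finite point configurations in $\R^3$. For $\xi\in\X$ we write $\xi\pm k$ for the configuration with the point $k$ added or removed, $N(\xi)$ for the number of points, and $K(\xi)=\sum_{k\in\xi}k$. We equip $\X$ with the measure $m=\sum_{n\ge0}\nu^{\otimes n}/n!$, which satisfies the Mecke formula
\begin{equation}\label{mecke}
\int\sum_{k\in\xi}\varphi(k,\xi-k)\,m(d\xi)=\iint\varphi(k,\xi)\,\nu(dk)\,m(d\xi)\,,\qquad\varphi\ge0 .
\end{equation}
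Let $\Hi=L^2(\X,m)$. The vacuum $\Omega=\ind_{\{\emptyset\}}$ is a unit vector of $\Hi$. We write $\br{k}=\max(1,|k|)$.

\subsubsection*{The polaron Hamiltonian}

For $P\in\R^3$, the Fr\"ohlich Hamiltonian is
\begin{equation}\label{def:H}
H(P)g(\xi)=\Bigl(\tfrac12|P-K(\xi)|^2+N(\xi)\Bigr)g(\xi)-\sum_{k\in\xi}g(\xi-k)-\int g(\xi+k)\,\nu(dk)\,,
\end{equation}
understood as a quadratic form, see Appendix~\ref{app:form}. Let $v=(d\nu/dk)^{1/2}$. Multiplication of the $n$-point component by $(-1)^n(n!)^{-1/2}\prod_i v(k_i)$ maps $\Hi$ unitarily onto the symmetric Fock space, and turns \eqref{def:H} into the usual expression $\frac12|P-P_f|^2+N+\int v(k)(a_k+a_k^*)\,dk$.

Let $E(P)=\inf\operatorname{spec}H(P)$ and $E_*=E(0)+1$. Testing with $\Omega$ gives $E_*\le1$. A \emph{ground state} is an eigenvector for the eigenvalue $E(P)$. The only result on the polaron that we use without proof is the following, see \cite{Mo06} and also \cite{Sp}:
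\begin{equation}\label{hvz}
\inf\operatorname{spec}_{\rm ess}H(P)=E_*\qquad\text{for every }P\in\R^3 .
\end{equation}
We define the vacuum amplitude, the Green function and the quasi-particle weight by
\begin{gather*}
f_P(T)=(\Omega,e^{-TH(P)}\Omega)\,,\qquad
G(P,z)=\int_0^\infty e^{zT}f_P(T)\,dT\in(0,\infty]\,,\\
Z(P)=\|\ind_{\{E(P)\}}(H(P))\,\Omega\|^2 .
\end{gather*}
These depend on $P$ only through $x=|P|^2/2$, and we use both variables.

\subsection{Main results}

Our first result shows that the band ends.

\begin{thm}[Critical momentum]\label{thm:main}
There is a universal constant $C$ such that for every $\alpha>0$ there exists $P_c\in[\sqrt2,\,C(1+\alpha)^5]$ with the following properties.
\begin{enumerate}[\rm a)]
\item If $|P|<P_c$, then $E(P)<E(0)+1$ and $H(P)$ has a ground state.
\item If $|P|\ge P_c$, then $E(P)=E(0)+1$ and $H(P)$ has no ground state.
\end{enumerate}
\end{thm}

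The second result gives the critical exponents. We write $a\asymp a'$ when $a/a'$ lies between two positive constants which depend only on $\alpha$.

\begin{thm}[Behavior at the end point]\label{thm:end}
Let $\alpha>0$.
\begin{enumerate}[\rm a)]
\item For $1\le|P|<P_c$,
\[
E(0)+1-E(P)\asymp(P_c-|P|)^2\,,\qquad Z(P)\asymp P_c-|P|\,.
\]
\item For $P_c\le|P|\le P_c+1$ and $0<\delta\le1$,
\[
G(P,E_*-\delta)\asymp\frac1{|P|-P_c+\sqrt\delta}\,.
\]
\end{enumerate}
\end{thm}

\begin{rem}
In the language of renewal theory, the cycles of the phonon queue, tilted by the exponent $E(P)$, form a renewal process which is positive recurrent for $|P|<P_c$, null recurrent for $|P|=P_c$, and transient for $|P|>P_c$. This can be read from \eqref{takacs} below.
\end{rem}

\begin{rem}
The dimension enters Theorem~\ref{thm:main} through the local integrability of $|k|^{-2}$ in the proof of Corollary~\ref{cor:large}. This fails in dimensions one and two, in agreement with \cite{Sp}. The exponent $5$ is not expected to be optimal: the strong coupling asymptotics of \cite{BS,MMS} suggest that $P_c$ is of order $\alpha^2$.
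\end{rem}

The work closest to ours is that of Polzer \cite{Po}. It builds on the description of the polaron path measure by a queue of overlapping intervals, due to Mukherjee and Varadhan \cite{MV} and developed by Betz and Polzer \cite{BP}. Polzer proves that $E$ is nondecreasing and concave in $|P|^2$, and relates ground states to the Laplace transform of a cycle. Section~\ref{sec:queue} rederives what we need of this in momentum variables. What was missing is the finiteness of that transform at the threshold $E_*$ for large $P$, which is provided by Corollary~\ref{cor:large}. The results of \cite{BS,MMS} determine $E(P)-E(0)$ up to errors which vanish as $\alpha\to\infty$, and so do not decide whether the threshold is attained.

Some other ingredients are adapted from earlier work. The chain which covers a busy period is the lace of Brydges and Spencer \cite{BrSp}. The ultraviolet estimate is that of Lieb and Yamazaki \cite{LY}. The exclusion of a ground state, once $E(P)=E_*$ is known, is a version of an argument of M{\o}ller \cite{Mo05}. The use of differential inequalities for critical exponents is classical in statistical mechanics.

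\section{The polaron as an infinite-server queue}\label{sec:queue}

In this section we write the semigroup as an integral over the paths of a queue. We then describe its regeneration at the empty state and its dependence on $P$.

\subsection{Histories}

A \emph{customer} is a triple $(s,t,k)$. It is present during $(s,t)$ and carries the momentum $k$. Let
\[
\lambda_T(ds,dt,dk)=\ind_{\{0<s<t<T\}}\,ds\,dt\,\nu(dk)\,.
\]
A \emph{history} of length $T$ with final state $\xi$ consists of one customer $(s,T,k)$ for each $k\in\xi$, together with a finite set of further customers. Let $M_T^\xi$ be the product of Lebesgue measure on $(0,T)^{N(\xi)}$, for the arrival times of the former, and of $\sum_n\lambda_T^{\otimes n}/n!$, for the latter. We write $\xi_t$ for the configuration of the momenta present at time $t$. For a step function $Q:(0,T)\to\R^3$, the weight of a history is
\[
w_Q=\exp\Bigl(-\int_0^T\bigl(N(\xi_t)+\tfrac12|Q(t)-K(\xi_t)|^2\bigr)\,dt\Bigr).
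\]
If $\nu$ were finite and the kinetic term were absent, $w_QM_T^\emptyset$ would be proportional to the law of an $M/M/\infty$ queue with marked customers, started empty and restricted to being empty at time $T$.

Given $\kappa>0$, a momentum or a customer is called \emph{hard} if $|k|>\kappa$. Let $\Pi$ be the multiplication by the indicator of the configurations without hard points. Let $H_\kappa(Q)$ be the operator on $\Pi\Hi$ defined by \eqref{def:H} with $\nu$ restricted to $\{|k|\le\kappa\}$. The next statement is the Dyson expansion, and is proved in Appendix~\ref{app:dyson}.

\begin{prop}\label{prop:dyson}
The semigroups of $H(Q)$ and $H_\kappa(Q)$ preserve positivity. If $Q(\cdot)$ takes the values $Q_1,\dots,Q_r$ on successive intervals of lengths $\ell_1,\dots,\ell_r$ with sum $T$, then for $m$-almost every $\xi$, and in particular for $\xi=\emptyset$,
\[
\bigl(e^{-\ell_rH(Q_r)}\cdots e^{-\ell_1H(Q_1)}\Omega\bigr)(\xi)=\int w_Q\,dM_T^\xi\,.
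\]
Replacing a factor by $\Pi e^{-\ell_iH_\kappa(Q_i)}\Pi$ restricts the integral to the histories with no hard customer present in the $i$-th interval.
\end{prop}

We set
\[
\psi(\xi)=\psi_{P,z}(\xi)=\int_0^\infty e^{zT}\int w_P\,dM_T^\xi\,dT\,.
\]
Then $\psi(\emptyset)=G(P,z)$. For $z<E(P)$ we have $\psi=(H(P)-z)^{-1}\Omega$ and $\|\psi\|^2=\partial_zG(P,z)$.

Proposition~\ref{prop:dyson} will be used through the following \emph{marking rule}. The analogue of \eqref{mecke} for $M_T^\emptyset$ turns a sum over distinguished customers into an integral over them against $\lambda_T$, the other customers being again distributed according to $M_T^\emptyset$. Fix the momenta of the marked customers and the order of their arrivals and departures. These events cut $(0,T)$ into $r$ intervals. Suppose that on the $i$-th interval the number of marked customers present, called its \emph{level}, is $j_i$, and that their total momentum is $q_i$. Then the integral of $e^{zT}w_P$ over the unmarked customers and over the $r$ lengths is
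\begin{equation}\label{marking}
(\Omega,R_r\cdots R_1\Omega)\,,\qquad R_i=\bigl(H(P-q_i)+j_i-z\bigr)^{-1},
\end{equation}
provided that the operators to be inverted are bounded below by positive constants. On an interval where hard customers are forbidden, $H$ is replaced by $H_\kappa$ and $R_i$ is extended by zero outside $\Pi\Hi$.

\subsection{Regeneration at the empty state}

At a time when no customer is present, both the measure and the weight of a history factorize. Hence, if $\iota$ denotes the total idle time,
\begin{equation}\label{idle}
\int_0^\infty e^{zT}\int\iota\,w_P\,dM_T^\emptyset\,dT=G(P,z)^2 .
\end{equation}
Similarly, let $\Phi(P,z)$ be the integral of $e^{zT}w_P$ over one cycle, that is, an idle period followed by a busy period, with $T$ its duration. For $z<x$, summing over the number of cycles gives
\begin{equation}\label{takacs}
\Phi(P,z)=1-\frac1{(x-z)\,G(P,z)}\qquad\text{whenever }G(P,z)<\infty\,,
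\end{equation}
which is the counterpart of the formula of Tak\'acs \cite{Ta} used in \cite{CGMT}. It is thus equivalent to study $\Phi$ or $G$, and we work with $G$.

The empty state also detects the bottom of the spectrum. Let $\Cc_L$ be the set of configurations with at most $L$ points, all of norm at most $L$.

\begin{lem}\label{lem:vac}
\begin{enumerate}[\rm a)]
\item For all $L$ and $\bar P$ there is $c>0$ such that $e^{-H(P)}\Omega\ge c\,\ind_{\Cc_L}$ for $|P|\le\bar P$.
\item We have $E(P)=-\lim_{T\to\infty}T^{-1}\log f_P(T)$. In particular, $G(P,z)<\infty$ implies $E(P)\ge z$.
\item $H(P)$ has a ground state if and only if $Z(P)>0$. In that case $G(P,E(P))=\infty$, and $G(P,z)^2/\|\psi_{P,z}\|^2\to Z(P)$ as $z\uparrow E(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a), keep in Proposition~\ref{prop:dyson} only the histories with no customer besides those of the final state. If $|g|\le\ind_{\Cc_L}$, positivity then gives
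\[
(g,e^{-TH(P)}g)\le c^{-2}f_P(T+2)\,.
\]
The multiples of such functions $g$, as $L$ varies, are dense in $\Hi$. Letting $T\to\infty$ shows that their spectral measures have no mass below the support of the spectral measure of $\Omega$, and no atom at $E(P)$ if $Z(P)=0$. This proves b) and the equivalence in c). The rest of c) holds because $(E(P)-z)G$ and $(E(P)-z)^2\|\psi\|^2$ both tend to $Z(P)$.
\end{proof}

\subsection{Dependence on the total momentum}

Write $|k|^{-2}=\int_0^\infty e^{-u|k|^2}du$, and regard $u$ as a further mark of each customer. To a history with empty final state and customers $(s_i,t_i,k_i,u_i)_{i\le n}$ we associate
\begin{equation}\label{sigma}
\sigma=\min_{y\in\R^n}\Bigl\{\int_0^T\Bigl(1-\sum_iy_i\ind_{(s_i,t_i)}(t)\Bigr)^2dt+2\sum_iu_iy_i^2\Bigr\}.
\end{equation}
This does not depend on the momenta, and $\iota\le\sigma\le T$.

\begin{prop}\label{prop:gauss}
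The function $x\mapsto E(P)$ is continuous, nondecreasing and concave, and
\begin{equation}\label{lowerf}
f_P(T)\ge e^{-xT}f_0(T)\,,\qquad E(P)\le E(0)+x\,.
\end{equation}
For $P\neq0$ and $z<E(P)$, with the marks $u_i$ included in the integration,
\begin{equation}\label{dx}
-\partial_xG=\int_0^\infty e^{zT}\int\sigma\,w_P\,dM_T^\emptyset\,dT\,.
\end{equation}
\end{prop}

\begin{proof}
Fix the times and the marks $u_i$. The expression
\[
\tfrac12\int_0^T|P-K(\xi_t)|^2dt+\sum_iu_i|k_i|^2
\]
is quadratic in $(k_i)$. Its Hessian is positive definite and does not depend on $P$, and its minimum is $x\sigma$, attained at $k_i=y_iP$. The Gaussian integral over $(k_i)$ is therefore $e^{-x\sigma}$ times a positive factor independent of $P$. Hence $f_P(T)$ is the Laplace transform in $x$ of a positive measure on $[0,T]$. It is nonincreasing and log-convex in $x$, and satisfies the first bound in \eqref{lowerf}. Lemma~\ref{lem:vac}~b) gives the assertions on $E$. Finally, $G$ is a Laplace transform in $x$ which is finite near the point considered, so it can be differentiated under the integral.
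\end{proof}

\section{Domination of the busy periods}\label{sec:dom}

We first bound the products \eqref{marking}. We then apply the bound to the queue of hard customers, and to the service period of a single customer.

\subsection{Resolvent estimates}

Let $\mu=(1+\alpha^2)^{1/2}$ and $b=427\mu^2$. It is shown in Appendix~\ref{app:form} that if $\widetilde H$ denotes $H(Q)$ or $H_\kappa(Q)$, then
\begin{equation}\label{form}
\widetilde H\ge\tfrac14|Q-K|^2+\tfrac12N-104\mu^2 .
\end{equation}
For $j\ge0$ let $\mu_j=(\mu^2+j)^{1/2}$, and let $D_j(Q)$ be the multiplication by $(|Q-K|^2+\mu_j^2)^{1/2}$.

\begin{lem}\label{lem:res}
\begin{enumerate}[\rm a)]
\item Let $z\le3/2$, assume that $\widetilde H+j-z\ge\gamma>0$, and let $R=(\widetilde H+j-z)^{-1}$. For $i\in\{1,2\}$,
\[
R^i=D_j(Q)^{-1}B\,D_j(Q)^{-1}\qquad\text{with}\quad\|B\|\le b\max(1,1/\gamma)^i .
\]
\item We have $\|D_j(Q)^{-1}\Omega\|\le\br{Q}^{-1}$ and, with $l=\min(j,j')$,
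\[
\|D_j(Q)^{-1}D_{j'}(Q-k)^{-1}\|\le\frac1{\mu_l\max(\mu_l,|k|)}\,.
\]
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{form},
\[
D_j(Q)^2\le4(\widetilde H+j-z)+423\mu^2\le b\max(1,1/\gamma)\,(\widetilde H+j-z)\,.
\]
Thus $S=D_j(Q)R^{1/2}$ satisfies $\|S\|^2\le b\max(1,1/\gamma)$, and we take $B=SR^{i-1}S^*$.

The first bound in b) is immediate. For the second, let $a=|Q-K|$ and $a'=|Q-k-K|$. The product $(a^2+\mu_l^2)(\mu_l^2+a'^2)$ is at least $\mu_l^4$. By the Cauchy--Schwarz inequality it is also at least $\mu_l^2(a+a')^2\ge\mu_l^2|k|^2$.
\end{proof}

A product \eqref{marking} is therefore bounded by one factor from a) for each interval, one factor from b) for each arrival or departure of a marked customer, and two factors for the ends. For $z\le E_*$ we set
\[
\chi(Q)=\max\Bigl\{1,\frac1{E(Q)+1-z}\Bigr\}\in[1,\infty]\,.
\]
An interval of level $1$ with marked momentum $k$ contributes $b\,\chi(P-k)$. Intervals of level at least $2$ have $\gamma\ge1$ and are harmless.

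\subsection{The auxiliary queue of hard customers}

Consider a history with empty final state. Almost surely all its arrival and departure times are distinct. We define its \emph{chain} $c_j=(s_j,t_j,k_j)$, $1\le j\le n$, as follows. The customer $c_1$ is the first hard customer to arrive. If some hard customers are present at time $t_j$, then $c_{j+1}$ is the one among them who leaves last. Otherwise $c_{j+1}$ is the first hard customer to arrive after $t_j$, and the construction stops if there is none.

\begin{lem}\label{lem:chain}
No hard customer is present outside $\bigcup_j[s_j,t_j]$. No interval $(s_j,t_j)$ is contained in that of another hard customer. The sequences $(s_j)$ and $(t_j)$ are increasing, and $t_j<s_{j+2}$.
\end{lem}

\begin{proof}
The first assertion and the monotonicity of $(t_j)$ are clear from the construction. If $c_j$ starts a busy period of the hard queue, no hard customer is present at its arrival. Otherwise, a hard customer whose interval contained that of $c_j$ would be present at $t_{j-1}$ and would leave after $c_j$, contrary to the choice of $c_j$. This proves the second assertion, and hence $s_j<s_{j+1}$. Finally, if $s_{j+2}<t_j$, then $c_{j+2}$ would be present at $t_j$ and would leave after $c_{j+1}$, which is impossible.
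\end{proof}

Consequently the chain cuts $(0,T)$ into $2n+1$ intervals. On every second one, exactly one member of the chain is present, successively $c_1,\dots,c_n$. The first and the last intervals contain no hard customer. Each of the $n-1$ remaining intervals either contains no hard customer, or is the overlap of two consecutive members.

\begin{prop}\label{prop:chain}
Let $z\le E_*$, $\kappa\ge1$ and $|P|\ge b\kappa$. If
\[
\Theta=\frac{2b^2}{\mu^2}\int_{|k|>\kappa}\frac{\chi(P-k)}{|k|^2}\,\nu(dk)<1\,,
\]
then $G(P,z)\le b/(1-\Theta)$.
\end{prop}

\begin{proof}
\emph{Step 1: The hard queue cannot stay empty for long.}
On $\Pi\Hi$ we have $|K|\le\kappa N$. In each configuration, either $|P-K|\ge|P|/2$ or $N\ge|P|/(2\kappa)$. By \eqref{form},
\[
H_\kappa(P)\ge\min\Bigl(\frac{|P|^2}{16},\frac{|P|}{4\kappa}\Bigr)-104\mu^2\ge2\ge z+1\,.
\]

\emph{Step 2: Domination.}
Write $G(P,z)$ as an integral over histories, and mark the chain. We keep the order of the events described after Lemma~\ref{lem:chain}, and the condition that no hard customer is present on the intervals of level $0$. We drop all the other conditions which make the marked customers the chain of the history. Since the weights are positive, this can only increase the integral.

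For a chain of $n$ members there are at most $2^n$ possible orders. For each order and given $k_1,\dots,k_n$, the marking rule yields a product of $2n+1$ resolvents. Each of them is of one of the forms
\[
\Pi(H_\kappa(P)-z)^{-1}\Pi\,,\quad(H(P-k_j)+1-z)^{-1},\quad(H(P-k_j-k_{j+1})+2-z)^{-1},
\]
and the second form occurs exactly once for each $j$.

\emph{Step 3: Summation.}
We apply Lemma~\ref{lem:res}. The $n+1$ resolvents of the first and third forms have $\gamma\ge1$ and contribute $b$ each. The others contribute $b\,\chi(P-k_j)$. The arrival and the departure of $c_j$ contribute at most $1/(\mu|k_j|)$ each, and the ends at most $1$. Integrating over the momenta, we find that chains of $n$ members contribute at most $b\,\Theta^n$. It remains to sum over $n\ge0$.
\end{proof}

We use this bound twice, first below the threshold and then at the threshold.

\begin{cor}\label{cor:large}
Let $P_1=11b^3/\mu$. Then
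\begin{equation}\label{parabola}
E(Q)-E(0)\ge\tfrac12\min\bigl(1,|Q|^2/P_1^2\bigr)\qquad\text{for all }Q\in\R^3,
\end{equation}
and $G(P,E_*)\le2b$ for $|P|\ge2P_1$.
\end{cor}

\begin{proof}
Take $\kappa=11b^2/\mu$, so that $P_1=b\kappa$. Let $\theta=b^2\alpha/(\pi^2\mu^2)$. Then
\[
\Theta=\theta\int_{|k|>\kappa}\chi(P-k)\,|k|^{-4}\,dk\,,\qquad\frac{8\pi\theta}{\kappa}\le\frac8{11\pi}\le\frac14\,.
\]
For $z=E(0)+1/2$ we have $\chi\le2$, hence $\Theta\le1/4$. Proposition~\ref{prop:chain} and Lemma~\ref{lem:vac}~b) give $E(P)\ge E(0)+1/2$ for $|P|\ge P_1$. The concavity in Proposition~\ref{prop:gauss} then yields \eqref{parabola}.

For $z=E_*$ it follows that $\chi(Q)\le2+2P_1^2|Q|^{-2}\ind_{\{|Q|<P_1\}}$. If $|P|\ge2P_1$ and $|P-k|<P_1$, then $|k|\ge P_1$. Hence
\[
\Theta\le\frac{8\pi\theta}{\kappa}+\frac{\theta}{P_1^4}\int_{|Q|<P_1}\frac{2P_1^2}{|Q|^2}\,dQ=\frac{8\pi\theta}{\kappa}+\frac{8\pi\theta}{P_1}\le\frac12\,.\qedhere
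\]
\end{proof}

\subsection{The service period of one customer}

From now on we fix $\bar P\ge1$ and assume that
\begin{equation}\label{domain}
1\le|P|\le\bar P\,,\qquad E(0)\le z<E(P)\,,\qquad\delta=E_*-z\in(0,1]\,.
\end{equation}
The letter $A$ denotes positive constants which depend only on $\alpha$ and $\bar P$. By \eqref{parabola},
\begin{equation}\label{chi}
\chi(Q)\le A\Bigl(1+\frac1{|Q|^2+\delta}\Bigr).
\end{equation}

\begin{lem}\label{lem:int}
Uniformly in $a\in\R^3$ and under \eqref{domain},
\[
\int\frac{\chi(P-k)}{\br{a-k}^2}\,\nu(dk)\le A\,,\qquad\int\frac{\chi(P-k)^2}{\br{a-k}^2}\,\nu(dk)\le\frac A{\sqrt\delta}\,,
\]
and
\[
\int_{|k|>L}\frac{\chi(P-k)}{\br{k}^{3/4}\br{a-k}}\,\nu(dk)\le\varepsilon(L)\,,\qquad L\ge0\,,
\]
where $\varepsilon$ is a bounded function which tends to $0$ at infinity.
\end{lem}

\begin{proof}
On the ball $|k-P|\le1/2$ the density of $\nu$ is bounded. By \eqref{chi}, the integrals of $\chi(P-k)$ and $\chi(P-k)^2$ over this ball are at most $A$ and $A\delta^{-1/2}$. Outside the ball, $\chi(P-k)\le A$. The region $|k|\le1$ has finite $\nu$-measure. On $|k|>1$ we use H\"older's inequality: the functions $|k|^{-2}$ and $\br{k}^{-2}$ are in $L^2$, while $|k|^{-11/4}\in L^{4/3}$ and $\br{k}^{-1}\in L^4$. For $L>\bar P+1$ only this last region contributes to the third integral, and the $L^{4/3}$ norm over $\{|k|>L\}$ tends to $0$.
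\end{proof}

Consider a time interval of length $\tau$ throughout which a customer of momentum $k$ is present. Suppose that the other customers present at its beginning have momenta $\xi'$ and all leave before its end. Suppose that the other customers present at its end have momenta $\xi$ and all arrived after its beginning. We mark $k$ and the customers of $\xi'$ and $\xi$. Let $\tau_1$ be the time spent at level $1$, and $\tau_2=\tau-\tau_1$.

For a function $\varphi\ge0$ of $(k,\tau_1,\tau_2)$, let $\Gamma_k[\varphi](\xi',\xi)$ be the integral of $\varphi\,e^{z\tau}w_P$ over $\tau$, over the departure times of $\xi'$ and the arrival times of $\xi$, and over the remaining customers with respect to $M_\tau^\emptyset$. We write $\Gamma_k$ for $\Gamma_k[1]$.

This kernel appears in two exact decompositions. First, cut a history with final state $\xi\neq\emptyset$ at the arrival of the oldest customer of $\xi$. All the other customers present at that moment leave before the end, so that
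\begin{equation}\label{oldest}
\psi(\xi)=\sum_{k\in\xi}\int\psi(\xi')\,\Gamma_k(\xi',\xi-k)\,m(d\xi')\,.
\end{equation}
Second, call a customer \emph{maximal} if its interval is not contained in that of another customer. Cut a history with empty final state at the arrival and at the departure of a maximal customer, and reverse time in the last piece. This gives
\begin{multline}\label{maximal}
\int_0^\infty e^{zT}\int\Bigl(\sum_{\text{maximal customers}}\varphi\Bigr)w_P\,dM_T^\emptyset\,dT\\
=\iiint\psi(\xi')\,\Gamma_k[\varphi](\xi',\xi)\,\psi(\xi)\,m(d\xi')\,m(d\xi)\,\nu(dk)\,.
\end{multline}

We now dominate the kernel by a product. For $N(\xi)=n$ let
\[
W(\xi)=(4b)^n(n!)^{3/8}\prod_{q\in\xi}\br{q}^{-3/4}.
\]
Since $\int\br{q}^{-3/2}\nu(dq)<\infty$, we have
\begin{equation}\label{W}
\int(N+1)W^2\,dm\le\sum_{n\ge0}(n+1)A^n(n!)^{-1/4}<\infty\,.
\end{equation}

\begin{prop}\label{prop:kernel}
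For $i\in\{0,1\}$,
\[
\Gamma_k\bigl[\tau_1^{\,i}e^{\tau_2/2}\bigr](\xi',\xi)\le2b\,\chi(P-k)^{1+i}\,\frac{W(\xi')}{\br{P-k-K(\xi')}}\,\frac{W(\xi)}{\br{P-k-K(\xi)}}\,.
\]
\end{prop}

\begin{proof}
Let $n=N(\xi)$ and $n'=N(\xi')$. The $n$ arrivals and $n'$ departures can be ordered in $(n+n')!\le2^{n+n'}n!\,n'!$ ways. Fix an order and apply the marking rule and Lemma~\ref{lem:res}.

There are $n+n'+1$ intervals. At most one has level $1$, since this requires that all of $\xi'$ has left and none of $\xi$ has arrived. If it exists, it contributes $b\,\chi(P-k)^{1+i}$, because the factor $\tau_1$ squares the resolvent. If it does not exist, then $\tau_1=0$. On the other intervals the factor $e^{\tau_2/2}$ replaces $z$ by $z+1/2$. Then $\gamma\ge1/2$, and each of them contributes at most $2b$.

An event concerning a momentum $q$, between the levels $l$ and $l+1$, contributes at most
\[
\frac1{\mu_l\max(\mu_l,|q|)}\le l^{-5/8}\br{q}^{-3/4}.
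\]
We have $l\ge r$ at the $r$-th arrival, and also at the $r$-th departure counted from the last one. All the events together thus contribute at most $(n!\,n'!)^{-5/8}\prod_{q\in\xi+\xi'}\br{q}^{-3/4}$. The two ends give the denominators in the statement. Multiplying these bounds proves the result.
\end{proof}

The following Harnack inequality shows that the weight of the empty state controls $\psi$, uniformly up to the threshold. Let
\[
h(\xi)=\frac1{\br{P-K(\xi)}}\sum_{k\in\xi}\chi(P-k)\,W(\xi-k)\,.
\]

\begin{prop}\label{prop:harnack}
Under \eqref{domain}, $\int W\psi\,dm\le A\,G(P,z)$, and $\psi(\xi)\le A\,G(P,z)\,h(\xi)$ for $\xi\ne\emptyset$.
\end{prop}

\begin{proof}
Let $J=\int W\psi\,dm$, which is finite since $W$ and $\psi$ belong to $\Hi$. By \eqref{oldest} and Proposition~\ref{prop:kernel},
\begin{equation}\label{pointwise}
\psi(\xi)\le2b\,J\,h(\xi)\,,\qquad\xi\neq\emptyset\,.
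\end{equation}
We have $W(\xi+k)\le4b\,(N(\xi)+1)\br{k}^{-3/4}W(\xi)$. Moreover, if $\xi+k\notin\Cc_L$, then $|k|>L$ or $\xi\notin\Cc_{L-1}$. By \eqref{mecke} and Lemma~\ref{lem:int},
\[
\int_{\X\setminus\Cc_L}Wh\,dm\le4b\,\varepsilon(L)\int(N+1)W^2dm+4b\,\varepsilon(0)\int_{\X\setminus\Cc_{L-1}}(N+1)W^2dm\,.
\]
By \eqref{W}, we can fix $L$, depending only on $\alpha$ and $\bar P$, so that this is at most $1/(4b)$. Then \eqref{pointwise} gives $J\le\int_{\Cc_L}W\psi\,dm+J/2$. Since $W$ is bounded on $\Cc_L$, Lemma~\ref{lem:vac}~a) yields
\[
J\le A\,(e^{-H(P)}\Omega,\psi)=A\int_0^\infty e^{zT}f_P(T+1)\,dT\le A\,e^{-E(0)}G(P,z)\,.
\]
The second assertion now follows from \eqref{pointwise}.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

Both theorems rest on Corollary~\ref{cor:large} and on two differential inequalities for $F=1/G$, regarded as a function of $(x,z)$.

\begin{prop}\label{prop:diff}
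Under \eqref{domain},
\[
\frac1{A\sqrt\delta}\le-\partial_zF\le\frac A{\sqrt\delta}\,,\qquad1\le\partial_xF\le A\,.
\]
\end{prop}

\begin{proof}
We write $G=G(P,z)$, and recall that $-\partial_zF=\|\psi\|^2/G^2$ and $\partial_xF=-\partial_xG/G^2$.

\paragraph{Step 1: Lower bound in $z$.}
By \eqref{hvz}, $E(0)$ is an eigenvalue of $H(0)$, so that $Z(0)>0$ by Lemma~\ref{lem:vac}. In \eqref{oldest} keep only the term $\xi'=\emptyset$, in which the customer finds the queue empty. Using \eqref{lowerf} and $f_0(T)\ge Z(0)e^{-TE(0)}$, we get
\[
\psi(\{k\})\ge G\,\Gamma_k(\emptyset,\emptyset)=G\cdot G(P-k,z-1)\ge\frac{G\,Z(0)}{\frac12|P-k|^2+\delta}\,.
\]
The density of $\nu$ is bounded below on $\{|k-P|\le1\}$. Integrating the square over this ball gives $\|\psi\|^2\ge G^2/(A\sqrt\delta)$.

\paragraph{Step 2: Upper bound in $z$.}
By the Cauchy--Schwarz inequality and \eqref{mecke},
\[
\int h^2\,dm\le\int(N(\xi)+1)W(\xi)^2\int\frac{\chi(P-k)^2}{\br{P-K(\xi)-k}^2}\,\nu(dk)\,m(d\xi)\,.
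\]
This is at most $A\delta^{-1/2}$ by Lemma~\ref{lem:int} and \eqref{W}. Proposition~\ref{prop:harnack} gives $\|\psi\|^2\le G^2+AG^2\delta^{-1/2}$.

\paragraph{Step 3: Lower bound in $x$.}
Since $\sigma\ge\iota$, formulas \eqref{dx} and \eqref{idle} give $-\partial_xG\ge G^2$.

\paragraph{Step 4: Upper bound in $x$.}
Build the chain of a history while regarding all its customers as hard. By Lemma~\ref{lem:chain} its members are maximal, they cover the busy periods, and at most two of them are present at a time. In \eqref{sigma}, take $y=1$ for the members with $2u_j\le t_j-s_j$, and $y=0$ for all other customers. The integrand is then at most $1$. It vanishes except at idle times, on the intervals of the members with $y=0$, and on the overlaps of consecutive members. Hence
\[
\sigma\le\iota+\sum_j\min(2u_j,\,t_j-s_j)+\sum_{j\ge2}(t_{j-1}-s_j)^+ .
\]
The overlap $(t_{j-1}-s_j)^+$ is at most the time $\tau_2$ associated with $c_j$. We bound the minimum by $2u_j$ if $|k_j|>1/2$, and by the duration $\tau_1+\tau_2$ otherwise. We then extend the sums to all maximal customers.

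Insert this bound in \eqref{dx}. Integration over $u$ replaces the factor $2u$ by $2|k|^{-2}$, which is at most $8$ when $|k|>1/2$. Each maximal customer therefore contributes at most
\[
\varphi=8\,e^{\tau_2/2}\bigl(1+\tau_1\ind_{\{|k|\le1/2\}}\bigr).
\]
If $|k|\le1/2$, then $|P-k|\ge1/2$ and $\chi(P-k)\le A$. By \eqref{idle}, \eqref{maximal} and Proposition~\ref{prop:kernel},
\[
-\partial_xG\le G^2+A\Bigl(\int W\psi\,dm\Bigr)^2\sup_{a,a'}\int\frac{\chi(P-k)}{\br{a-k}\br{a'-k}}\,\nu(dk)\,.
\]
The supremum is at most $A$ by the Cauchy--Schwarz inequality and Lemma~\ref{lem:int}. Proposition~\ref{prop:harnack} gives $-\partial_xG\le AG^2$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}}

By \eqref{hvz} we have $E(P)\le E_*$ for all $P$. By Corollary~\ref{cor:large} and Lemma~\ref{lem:vac}~b), equality holds for $|P|\ge2P_1=22\cdot427^3\mu^5$. Since $E$ is continuous and nondecreasing in $|P|$, there is $P_c\le2P_1$ such that $E(P)=E_*$ if and only if $|P|\ge P_c$. The bound \eqref{lowerf} gives $P_c\ge\sqrt2$.

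If $|P|<P_c$, then $E(P)$ lies below the essential spectrum and is an eigenvalue.

Let $|P|\ge P_c$. Proposition~\ref{prop:diff} with $\bar P=|P|$ shows that $G^2/\|\psi\|^2\le A\sqrt\delta$, which tends to $0$ as $z\uparrow E_*=E(P)$. By Lemma~\ref{lem:vac}~c) there is no ground state. \qed

\subsection*{Proof of Theorem~\ref{thm:end}}

Take $\bar P=P_c+1$ and let $x_c=P_c^2/2$. Let $1\le|P|<P_c$ and $z=E(P)$. Being concave and smaller than $E_*$ on $[0,x_c)$, the function $E$ is strictly increasing on $[0,x_c]$. Hence \eqref{domain} holds at $(x',z)$ for every $x'\in(x,x_c]$.

As $x'\downarrow x$, monotone convergence and Lemma~\ref{lem:vac}~c) give $G(x',z)\uparrow G(x,z)=\infty$, that is, $F(x',z)\to0$. Integrating the bounds on $\partial_xF$ over $(x,x_c]$, we obtain
\begin{equation}\label{intx}
F(x_c,E(P))\asymp x_c-x\asymp P_c-|P|\,.
\end{equation}
Letting $|P|\uparrow P_c$ shows that $F(x_c,z)\to0$ as $z\uparrow E_*$. Integrating the bounds on $\partial_zF$ then yields
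\begin{equation}\label{intz}
F(x_c,E_*-\delta)\asymp\sqrt\delta\,,\qquad0<\delta\le1\,.
\end{equation}
Comparing \eqref{intx} with \eqref{intz} at $\delta=E_*-E(P)$ gives $E_*-E(P)\asymp(P_c-|P|)^2$. By Lemma~\ref{lem:vac}~c) and Proposition~\ref{prop:diff},
\[
Z(P)=\lim_{z\uparrow E(P)}\frac1{-\partial_zF(x,z)}\asymp\sqrt{E_*-E(P)}\asymp P_c-|P|\,.
\]
This proves a). For b), start from \eqref{intz} and integrate the bounds on $\partial_xF$ from $x_c$ to $x$. \qed

\appendix
\section{Appendix}

\subsection{Definition of the Hamiltonian and proof of \eqref{form}}\label{app:form}

For real $\phi\in L^2(\nu)$ let $a(\phi)g(\xi)=\int\phi(k)g(\xi+k)\,\nu(dk)$. By \eqref{mecke} its adjoint is $a^*(\phi)g(\xi)=\sum_{k\in\xi}\phi(k)g(\xi-k)$. We recall the standard bounds
\[
\|a(\phi)g\|\le\|\phi\|\,\|N^{1/2}g\|\,,\qquad\|a^*(\phi)g\|\le\|\phi\|\,\|(N+1)^{1/2}g\|\,.
\]
Let $p(\xi)=|Q-K(\xi)|$. The form of $H(Q)$ is
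\[
\tfrac12\|pg\|^2+\|N^{1/2}g\|^2-2\operatorname{Re}\iint\overline{g(\xi)}\,g(\xi+k)\,\nu(dk)\,m(d\xi)\,,
\]
on the set of $g\in\Hi$ for which the first two terms are finite. We split the last term at $|k|=\Lambda$.

Since $\nu(|k|\le\Lambda)=2\alpha\Lambda/\pi$, the part $|k|\le\Lambda$ is at most
\[
2(2\alpha\Lambda/\pi)^{1/2}\|g\|\,\|N^{1/2}g\|\le\tfrac14\|N^{1/2}g\|^2+\frac{8\alpha\Lambda}\pi\|g\|^2
\]
in absolute value. For the other part we use $1\le(p(\xi)+p(\xi+k))/|k|$. With $\phi(k)=|k|^{-1}\ind_{\{|k|>\Lambda\}}$, whose squared norm is $2\alpha/(\pi\Lambda)$, it is at most
\begin{equation}\label{uv}
2\bigl(p|g|,a(\phi)|g|\bigr)+2\bigl(a^*(\phi)|g|,p|g|\bigr)\le4\Bigl(\frac{2\alpha}{\pi\Lambda}\Bigr)^{1/2}\|pg\|\,\|(N+1)^{1/2}g\|\,.
\end{equation}
For $\Lambda=128\alpha/\pi$, the two parts together are at most
\[
\tfrac14\|pg\|^2+\tfrac12\|N^{1/2}g\|^2+\bigl(104\alpha^2+\tfrac14\bigr)\|g\|^2 .
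\]
The form is therefore closed and bounded below, by the KLMN theorem, and the operator $H(Q)$ which it defines satisfies \eqref{form}. The estimates remain true when the integral over $k$ is restricted to a subset of $\R^3$, which covers $H_\kappa(Q)$.

\subsection{Proof of Proposition~\ref{prop:dyson}}\label{app:dyson}

Let $H_0=\frac12|Q-K|^2+N$ and $V_\Lambda=a(\ind_{\{|k|\le\Lambda\}})+a^*(\ind_{\{|k|\le\Lambda\}})$. Since $H_0\ge N$, the norm of $V_\Lambda e^{-tH_0}$ is at most a constant times $1+t^{-1/2}$. The Dyson series
\[
e^{-\ell(H_0-V_\Lambda)}=\sum_{n\ge0}\int_{0<t_1<\dots<t_n<\ell}e^{-(\ell-t_n)H_0}V_\Lambda\cdots V_\Lambda e^{-t_1H_0}\,dt_1\cdots dt_n
\]
therefore converges in norm, and all its terms preserve positivity.

Expand each factor of the product in Proposition~\ref{prop:dyson} in this way, apply the result to $\Omega$, and evaluate at $\xi$. Reading backward in time, each factor $V_\Lambda$ does one of two things. It may remove a point of the current configuration, which records the arrival of that customer. Or it may add a point integrated against $\nu$, which records the departure of a new customer. The factors $e^{-tH_0}$ produce the weight $w_Q$, and the vector $\Omega$ forces the initial configuration to be empty. Every history whose momenta have norm at most $\Lambda$ is obtained exactly once, with the measure $M_T^\xi$. In a factor $\Pi e^{-\ell H_\kappa}\Pi$, the projections exclude hard customers at the ends of the interval, and the series contains no hard arrival or departure inside it.

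Finally let $\Lambda\to\infty$. By \eqref{uv}, $H_0-V_\Lambda$ converges to $H(Q)$ in the norm resolvent sense, so the semigroups converge. The integrals over histories converge by monotone convergence. \qed

\end{document}
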